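\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\divv}{div}

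\begin{document}
\title{The Rayleigh-Taylor mixing layer as a limit of smooth flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Rayleigh-Taylor instability can turn arbitrarily small perturbations into a macroscopic mixing layer, in a time that does not depend on their size. For every Atwood number we construct classical solutions of the unforced inhomogeneous incompressible Euler equations, and of the Navier-Stokes equations with vanishing viscosity, on a fixed time interval. Their initial data converge strongly to the flat unstable rest state, while the solutions converge weakly to a mixing layer of width proportional to $gt^2$. The limit is the energy conserving member of the family of subsolutions found by Gebhard and Kolumb\'an, and it attains the constant in the growth bound of Kalinin, Menon and Wu. The proof does not use convex integration. Our flows consist of thin fingers. They are strongly unstable, but the second variation of their action is positive, and we obtain them from a two-point boundary value problem in time.
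\end{abstract}

\section{Introduction}

A heavy fluid lying at rest on a lighter one is in equilibrium, but the equilibrium is unstable \cite{Rayleigh,Taylor}. In experiments the two fluids penetrate each other in a layer whose width grows like $gt^2$, see \cite{BM}. In this article we derive such a layer from classical solutions of the equations of motion.

We work in the infinite column $\Omega=\T\times\R$, $\T=\R/\Z$, with coordinates $(x,z)$, and consider
\begin{align}\label{eq:NS}
\begin{split}
\rho(\partial_tv+v\cdot\nabla v)+\nabla p&=\mu\Delta v-\rho ge_2,\\
\divv v&=0,\\
\partial_t\rho+v\cdot\nabla\rho&=0.
\end{split}
\end{align}
Here $g>0$ is the gravitational acceleration and $\mu\geq0$ is the viscosity. For $\mu=0$ these are the Euler equations. Given $0<\rho_-<\rho_+$, the flat configuration is
\begin{align}\label{eq:flat}
\rho_0=\begin{cases}\rho_+,&z>0,\\ \rho_-,&z<0,\end{cases}\qquad v_0=0.
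\end{align}
A linear mode of fixed wavelength and size $\delta$ needs a time of order $\log(1/\delta)$ to become visible. On a fixed time interval its effect therefore disappears as $\delta\to0$. It has been argued that nonlinear mixing survives in this limit, a phenomenon related to spontaneous stochasticity \cite{BBMS,Mai}.

The rigorous constructions of quadratically growing layers that we know of come from convex integration \cite{GK22,GK25,GKS}. For every $\lambda\in(0,1/2)$, Gebhard and Kolumb\'an \cite{GK25} obtain locally dissipative weak Euler solutions with data \eqref{eq:flat}. The averaged density of these solutions is the entropy solution of
\begin{align}\label{eq:law}
\partial_t\bar\rho+gt\,\partial_zF_\lambda(\bar\rho)=0,\qquad F_\lambda(r)=-\lambda\frac{(\rho_+-r)(r-\rho_-)}{\rho_++\rho_--r}.
\end{align}
The endpoint $\lambda=1/2$ gives a subsolution that conserves energy, and it is the extremal profile in the a priori bound of Kalinin, Menon and Wu \cite{KMW}. Solutions produced by convex integration are very irregular. This leaves open whether any such layer is the limit of classical flows, or of viscous ones. We show that the layer with $\lambda=1/2$ is a limit of both kinds.

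Let us write down this layer. Its mixing zone is
\[
\mathscr U=\Big\{(z,t):\ t>0,\ -\frac{\rho_+-\rho_-}{\rho_+}\,\frac{gt^2}4<z<\frac{\rho_+-\rho_-}{\rho_-}\,\frac{gt^2}4\Big\}.
\]
Outside $\mathscr U$ we set $\bar\rho=\rho_0$ and $\bar w_\pm=0$, and inside
\begin{align}\label{eq:target}
\bar\rho=\rho_++\rho_--\sqrt{\frac{\rho_+\rho_-}{1+4z/(gt^2)}},\qquad
\bar w_\pm=\sqrt{\frac{\rho_\mp}{\rho_\pm}\,g\Big(z+\frac{gt^2}4\Big)}-\frac{gt}2.
\end{align}
The volume fractions $\bar c_\pm$ are defined by $\bar c_++\bar c_-=1$ and $\bar c_+\rho_++\bar c_-\rho_-=\bar\rho$. The functions $\bar w_\pm$ are the vertical velocities of the two fluids.

\begin{theorem}\label{thm:main}
Let $\rho_+>\rho_->0$, $T>0$ and $m\geq2$. There exist initial data $(\rho_{0,j},v_{0,j})$ and numbers $\bar\mu_j>0$, $j\in\mathbb N$, with the following properties.
\begin{enumerate}[(i)]
\item The data converge to \eqref{eq:flat}: we have $\rho_-\leq\rho_{0,j}\leq\rho_+$ and, for every $r>0$,
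\[
\norm{v_{0,j}}_{L^\infty(\Omega)}+\sup_{\abs z\geq r}\int_\T\abs{\rho_{0,j}-\rho_0}\,dx\to0.
\]
\item For any viscosities $\mu_j\in[0,\bar\mu_j]$, system \eqref{eq:NS} has solutions $(\rho_j,v_j,p_j)$ of class $\cC^m$ on $\Omega\times[0,T]$ with these data. They are uniformly bounded in $\rho$ and $v$, and have no net flux through horizontal lines. For every continuous $G:\R\times\R^2\to\R$ and every $t_*>0$,
\begin{align}\label{eq:limit}
\int_\T G(\rho_j,v_j)\,dx\to\bar c_+G(\rho_+,\bar w_+e_2)+\bar c_-G(\rho_-,\bar w_-e_2)
\end{align}
uniformly for $(z,t)\in\R\times[t_*,T]$.
\end{enumerate}
\end{theorem}

\begin{remark}
a) The horizontal period of the solutions tends to zero, so \eqref{eq:limit} also holds as a weak limit without averaging in $x$. In particular $\rho_j\rightharpoonup\bar\rho$ and $\rho_jv_j\rightharpoonup gtF_{1/2}(\bar\rho)e_2$. The limits of the stress, the energy and its flux are those of the non-strict subsolution with $\lambda=1/2$ in \cite{GK25}. The same result holds in $\T^2\times\R$, since the solutions extend trivially to three dimensions.

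b) Smooth densities depending only on $z$ give solutions that stay at rest. The inviscid limit is therefore not determined by the strong limit of the data.

c) The perturbations are specially prepared, and we make no claim about generic ones. They are not confined to a neighbourhood of the interface: the initial density contains thin filaments of each fluid that run through the other one to $z=\pm\infty$. They are small in the uniformly local sense of (i).

d) The threshold $\bar\mu_j$ is tiny compared with the length scales of the data, and no energy is dissipated in the limit. We do not decide whether the dissipative layers with $\lambda<1/2$ are limits of unforced viscous flows.
\end{remark}

Take $G=\frac12\rho\abs v^2$ and $G=\rho$ in \eqref{eq:limit}, and let $A=\frac{\rho_+-\rho_-}{\rho_++\rho_-}$ be the Atwood number. The energies of the limit are computed in \cite[Section 3.3]{GK25}, and we obtain the following.

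\begin{corollary}
Let $t\in(0,T]$, and let $\Omega_L=\T\times(-L,L)$ contain the mixing zone at time $t$. Then
\[
\lim_{j\to\infty}\int_{\Omega_L}\frac12\rho_j\abs{v_j}^2=\lim_{j\to\infty}\int_{\Omega_L}(\rho_0-\rho_j)gz=(\rho_+-\rho_-)\frac{A^2g^3t^4}{24(1-A^2)}.
\]
\end{corollary}

This is exactly the constant in the upper bound of \cite{KMW}, which is proved there for a model with molecular diffusion.

\subsection{The two-stream system}

Our flows consist of thin vertical fingers. Formally the pressure is then constant across the fingers, and the volume fractions $c_\pm$ and vertical velocities $w_\pm$ of the two fluids satisfy
\begin{gather}\label{eq:twostream}
\begin{gathered}
\partial_tc_\pm+\partial_z(c_\pm w_\pm)=0,\qquad\rho_\pm(\partial_tw_\pm+w_\pm\partial_zw_\pm+g)=\Pi,\\
c_++c_-=1,\qquad c_+w_++c_-w_-=0.
\end{gathered}
\end{gather}
Here $-\Pi$ is the vertical pressure gradient. We write $c=c_+$ and
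\[
d(c)=\rho_+(1-c)+\rho_-c,\qquad\Phi(c)=\frac{(\rho_+-\rho_-)c(1-c)}{d(c)}.
\]
Then $\Phi'=1-\rho_+\rho_-d^{-2}$ and $\Phi''=-2(\rho_+-\rho_-)\rho_+\rho_-d^{-3}<0$. Define $V$ by $c_-w_-=-c_+w_+=V\Phi(c)$. Since
\[
\rho_-w_--\rho_+w_+=(\rho_+-\rho_-)V,\qquad\rho_-w_-^2-\rho_+w_+^2=-(\rho_+-\rho_-)V^2\Phi'(c),
\]
system \eqref{eq:twostream} is equivalent to
\begin{align}\label{eq:cV}
\partial_tc=\partial_z(V\Phi(c)),\qquad\partial_tV=\tfrac12\partial_z(V^2\Phi'(c))+g.
\end{align}
In terms of a potential $h$ with $\partial_th=V\Phi(c)$ and $\partial_zh=c$, this is the single equation
\begin{align}\label{eq:h}
\divv_{t,z}\big(\nabla\Lambda(\partial_th,\partial_zh)\big)=g,\qquad\Lambda(q,c)=\frac{q^2}{2\Phi(c)}.
\end{align}
We have $\partial_q^2\Lambda=1/\Phi$ and $\det\nabla^2\Lambda=V^2\abs{\Phi''}/(2\Phi)$. Thus \eqref{eq:h} is elliptic in space-time wherever $0<c<1$ and $V\neq0$.

The layer \eqref{eq:target} solves \eqref{eq:twostream} in $\mathscr U$ with $V=gt/2$ and with the constant $\Pi=g(\rho_++\rho_-)/2$. At the two fronts it is neither smooth nor elliptic.

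\subsection{Statement of results 1 -- Smooth flows from two streams}

Let $I=[t_0,t_1]$ and $S=\R\times I$, and write $H^\infty=\bigcap_kH^k$. We denote by $\cB$ the algebra of smooth functions $f$ on $S$ for which there are smooth functions $f^\uparrow(t)$ and $f^\downarrow(t)$ such that
\[
f-f^\uparrow\in H^\infty(S\cap\{z>0\}),\qquad f-f^\downarrow\in H^\infty(S\cap\{z<0\}).
\]
We call $f^\uparrow$ and $f^\downarrow$ the ends of $f$. If $f$ depends on a further parameter in a compact set, we require the same for all derivatives in this parameter.

\begin{definition}
A solution of \eqref{eq:twostream} on $S$ is \emph{regular} if $c,V\in\cB$ and if $c_+$, $c_-$, $V$ and $\Pi$ are bounded below by positive constants.
\end{definition}

\begin{theorem}\label{thm:realize}
Consider a regular solution of \eqref{eq:twostream} with
\begin{align}\label{eq:nofocus}
\partial_z\Pi\geq-\frac{\rho_-}{4\abs I^2},\qquad\partial_zw_\pm(\cdot,t_0)\geq-\frac1{4\abs I},
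\end{align}
and let $m\geq2$. For all large integers $N$ there is a $\cC^m$ solution $(\rho_N,v_N,p_N)$ of the Euler equations on $\Omega\times I$ that is $1/N$-periodic in $x$, has no net flux and satisfies $\rho_-\leq\rho_N\leq\rho_+$. As $N\to\infty$,
\[
\int_\T G(\rho_N,v_N)\,dx\to\sum_\pm c_\pm G(\rho_\pm,w_\pm e_2),\qquad\sup_x\abs{v_N}\leq\max_\pm\abs{w_\pm}+o(1),
\]
uniformly on $S$ and for every continuous $G$.

Moreover, for each such $N$ and all small $\mu>0$, system \eqref{eq:NS} has a $\cC^m$ solution on $\Omega\times I$ with the same initial data, the same period and no net flux. Its density and velocity converge uniformly to $(\rho_N,v_N)$ as $\mu\to0$.
\end{theorem}

No analyticity and no stability of the two-stream solution is assumed. Condition \eqref{eq:nofocus} says that the pressure is almost concave and that the streams are not initially compressed too fast.

\subsection{Statement of results 2 -- Two-stream solutions}

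The second ingredient is a regularization of \eqref{eq:target} by exact solutions which keeps the pressure almost concave.

\begin{proposition}\label{prop:streams}
Let $0<t_0<t_1$. For all small $\delta>0$ there is a regular solution of \eqref{eq:twostream} on $S$ such that, uniformly on $S$ as $\delta\to0$,
\begin{enumerate}[(a)]
\item $\partial_z\Pi\geq-o(1)$ and $\partial_zw_\pm(\cdot,t_0)\geq-o(1)$,
\item $\abs{w_\pm}\leq C_*t$, where $C_*$ depends only on $g$ and $\rho_\pm$,
\item $c_\pm\to\bar c_\pm$ and $c_\pm\abs{w_\pm-\bar w_\pm}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_0=1/j$ and $t_1=T+1$. Let $G_1,G_2,\dots$ be dense among the continuous functions on $[\rho_-,\rho_+]\times\{\abs v\leq C_*t_1+1\}$. Choose first $\delta$ in Proposition \ref{prop:streams}, and then $N\geq j$ and $\bar\mu_j$ in Theorem \ref{thm:realize}, such that for all $\mu\in[0,\bar\mu_j]$ the following holds on $S$: we have $\abs v\leq C_*t+1/j$, and for $G=G_1,\dots,G_j$ the two sides of \eqref{eq:limit} differ by at most $1/j$. Now shift time by $t_0$. The right-hand side of \eqref{eq:limit} is uniformly continuous for $t\geq t_*$, which gives (ii). For (i), take $G=\abs{\rho-\rho_\pm}$ and note that the mixing zone at time $t_0$ has width $O(j^{-2})$.
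\end{proof}

\subsection{Related results}

\subsubsection{Subsolutions}

The description of instabilities by subsolutions goes back to the work of De Lellis and Sz\'ekelyhidi \cite{DS}. For the Rayleigh-Taylor problem it was developed in \cite{GK22,GK25,GKS}, and selection by maximal dissipation or by least action is studied in \cite{GHK,GK25,KO}. We take the limit profile and the function $\Phi$ from \cite{GK25,KMW}. A degenerate elliptic problem of the type \eqref{eq:h} appears in \cite{GHK} for the Boussinesq system.

\subsubsection{Instability of classical solutions}

Ill-posedness of the problem with a sharp interface is proved in \cite{Ebin,KL}, and nonlinear instability of smooth density profiles in \cite{HG}. These results follow the growth of a linear mode and do not reach a mixing layer. To our knowledge, Theorem \ref{thm:main} is the first result in which classical or viscous flows with vanishing perturbations leave \eqref{eq:flat} at a fixed macroscopic rate.

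\subsubsection{Least action and the hydrostatic limit}

Several ideas in the proof are due to Brenier: the role of the pressure Hessian in the least action principle \cite{Br89}, the convex multi-phase model \cite{Br97}, and its relation to the hydrostatic approximation \cite{Br08}. The hydrostatic limit of the Cauchy problem is justified in \cite{Br03,Gr,MW} under a convexity condition on the velocity profile, which our flows violate. Likewise, the approximations of vortex sheets by smooth layers in \cite{BP,EFM} use analytic data and hold for a short time.

We avoid the Cauchy problem and impose conditions at both ends of the time interval. For vortex sheets this point of view goes back to Duchon and Robert \cite{DR}. We also use the semi-Lagrangian coordinates of Zakharov \cite{Za}, and the fact that the Lagrangian form of the equations loses no derivatives \cite{EM,Mar}. The regularity argument in Lemma \ref{lem:linear} is related to the Fredholm theory in \cite{EMP}.

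\section{Smooth flows via a two-point problem}\label{sec:realize}

In this section we prove the inviscid part of Theorem \ref{thm:realize}. The viscous part is in Appendix \ref{app}. We fix the two-stream solution and its potential $h$, and set $\eps=1/(2N)$. Constants may depend on this solution, on the order of approximation and on the number of derivatives, but not on $\eps$.

We use two facts about $\cB$.
\begin{enumerate}[(F1)]
\item If the coefficients, the source and the initial datum of a linear transport equation belong to $\cB$, then so does its solution.
\item If $L$ is a uniformly elliptic operator on $S$ in divergence form, with coefficients in $\cB$ and without lower order terms, then $L:\cB\to\cB$ is onto.
\end{enumerate}
In both cases one first solves the ordinary differential equations for the ends, and subtracts their solutions multiplied by cutoff functions $\chi^\uparrow(z)$, $\chi^\downarrow(z)$. The remaining problem has data in $H^\infty$. For (F1) it is solved by energy estimates. For (F2) it is solved by the Lax-Milgram lemma with Dirichlet conditions at $t_0$ and $t_1$, followed by elliptic regularity.

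\subsection{Intermediate streams}

To obtain a smooth flow we insert a continuum of streams between the two given ones. For $\beta\in[0,1]$ define $\rho^\beta$ by $1/\rho^\beta=(1-\beta)/\rho_++\beta/\rho_-$.

\begin{lemma}\label{lem:streams}
There is a smooth family $h^\beta$, with $h^0=h$, $h^1=z-h$ and $\partial_th^\beta,\partial_zh^\beta\in\cB$, such that $J^\beta=\partial_zh^\beta$ and $W^\beta=-\partial_th^\beta/J^\beta$ satisfy
\begin{align}\label{eq:streams}
\rho^\beta(\partial_tW^\beta+W^\beta\partial_zW^\beta+g)=\Pi,\qquad J^\beta\geq1/C,\qquad\partial_\beta W^\beta\geq1/C.
\end{align}
In particular $w_+=W^0\leq W^\beta\leq W^1=w_-$.
\end{lemma}

\begin{proof}
We solve the equation for $W^\beta$ with initial datum $(1-\beta)w_++\beta w_-$ by characteristics $Z(a,t)$, $Z(a,t_0)=a$. They satisfy $\ddot Z=\Pi(Z,t)/\rho^\beta-g$, and $Y=\partial_aZ$ solves $\ddot Y=Y\partial_z\Pi/\rho^\beta$. By \eqref{eq:nofocus} and Sturm comparison,
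\[
Y\geq\cos\frac{t-t_0}{2\abs I}-\frac12\sin\frac{t-t_0}{2\abs I}>\frac12.
\]
Hence $W^\beta$ is smooth with bounded derivatives. Subtracting its ends as in (F1) shows that $W^\beta\in\cB$. Next,
\[
(\partial_t+W^\beta\partial_z+\partial_zW^\beta)\,\partial_\beta W^\beta=\Pi\,(1/\rho_--1/\rho_+)>0,
\]
and initially $\partial_\beta W^\beta=w_--w_+\geq1/C$. This gives the last bound in \eqref{eq:streams}. Finally, let $h^\beta$ be transported by $W^\beta$, with initial datum $(1-\beta)h+\beta(z-h)$. Then $J^\beta$ solves the continuity equation with an initial datum that is bounded below, and (F1) applies.
\end{proof}

\subsection{Approximate solutions}

We label the streams by $\alpha\in\R/2\Z$, and all functions below that play the role of $h$, $W$ or $\rho$ are even in $\alpha$. Fix a smooth even function $\beta(\alpha)$ that is nondecreasing on $[0,1]$, vanishes on $[0,1/3]$ and equals $1$ on $[2/3,1]$. Fix smooth even functions $\kappa_\pm\geq0$ with $\int_0^1\kappa_\pm=1$, whose restrictions to $[0,1]$ are supported in $(0,1/3)$ and in $(2/3,1)$, respectively. Put
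\[
\kappa=\kappa_++\kappa_-+\eps,\qquad\rho=\rho^{\beta(\alpha)}.
\]
Let $H(\alpha,z,t)$ be even in $\alpha$ and satisfy $\partial_zH>0$ and
\begin{align}\label{eq:constraint}
\int_0^1\kappa H\,d\alpha=z.
\end{align}
We define
\[
J=\partial_zH,\quad W=-\partial_tH/J,\quad D=\partial_t+W\partial_z,\quad X=\int_0^\alpha\kappa J\,d\alpha',
\]
and we use $x=\eps X(\alpha,z,t)$ as a change of coordinates. By \eqref{eq:constraint}, the interval $0\leq\alpha\leq1$ corresponds to $0\leq x\leq\eps$. Until the end of Section \ref{sec:variation}, derivatives in $z$ and $t$ are taken at fixed $\alpha$.

The velocity field $v=(\eps DX,W)$ has $D$ as its material derivative, so it transports $\rho$. It is divergence-free, because the Jacobian $\eps\kappa J$ satisfies $\partial_tJ+\partial_z(JW)=0$. It is $2\eps$-periodic, and it is \emph{symmetric}, by which we mean that its first component is odd and its second component is even in $x$. For any function $P(z,t)$, the pressure
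\begin{align}\label{eq:pressure}
p=P-\eps^2\int_0^\alpha\rho\kappa JD^2X\,d\alpha'
\end{align}
solves the horizontal momentum equation exactly. The vertical component of $\nabla p$ is $\partial_zP+\eps^2\cN$, where
\[
\cN=\rho\,\partial_zX\,D^2X-\partial_z\int_0^\alpha\rho\kappa JD^2X\,d\alpha'.
\]
Thus $(\rho,v,p)$ solves the Euler equations with the additional force $f=Re_2$, where
\begin{align}\label{eq:residual}
R=\rho(DW+g)+\partial_zP+\eps^2\cN.
\end{align}

\begin{lemma}\label{lem:approx}
Let $K\geq2$. For small $\eps$ there exist $H$ and $P$ satisfying \eqref{eq:constraint} such that $\partial_tH$, $\partial_zH$ and $\partial_zP$ are bounded in $\cB$, and such that $R=O(\eps^K)$ in every space $H^k$ of the variables $(\alpha,z,t)$. Moreover,
\begin{align}\label{eq:firstorder}
H=h^{\beta(\alpha)}+\eps H_1+O(\eps^2),
\end{align}
where $H_1$ is a smooth function of $(\beta(\alpha),z,t)$, and the error refers to the $(t,z)$-gradient and all its derivatives.
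\end{lemma}

\begin{proof}
We look for formal series $H=\sum\eps^nH_n$ and $-\partial_zP=\sum\eps^n\Pi_n$ that satisfy \eqref{eq:constraint} and $R=0$. At order zero we take $H_0=h^{\beta(\alpha)}$ and $\Pi_0=\Pi$. At order $n\geq1$ we have to solve
\begin{align}\label{eq:ordern}
L^{\beta(\alpha)}H_n=\Pi_n+f_n,\qquad\int_0^1(\kappa_++\kappa_-)H_n\,d\alpha=-\int_0^1H_{n-1}\,d\alpha=:E_n.
\end{align}
Here $f_n\in\cB$ is even in $\alpha$ and is determined by the previous orders, $f_1=0$, and
\[
L^\beta\phi=-\rho^\beta\big(\partial_t\psi+\partial_z(W^\beta\psi)\big),\qquad\psi=\frac{\partial_t\phi+W^\beta\partial_z\phi}{J^\beta}.
\]
On the support of $\kappa_+$ the operator is $L^0$, and on the support of $\kappa_-$ it is $L^1$. With $f_\pm=\int_0^1\kappa_\pm f_n\,d\alpha$, the averages $H_\pm=\int_0^1\kappa_\pm H_n\,d\alpha$ must therefore satisfy
\[
L^0H_+=\Pi_n+f_+,\qquad L^1H_-=\Pi_n+f_-,\qquad H_++H_-=E_n.
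\]
This reduces to $(L^0+L^1)H_+=f_+-f_-+L^1E_n$, whose right-hand side lies in $\cB$. The operator $L^0+L^1$ is uniformly elliptic, because $w_--w_+\geq1/C$. By (F2) we find $H_+$, and with it $H_-$ and $\Pi_n$.

For each $\alpha$ we now solve the first equation in \eqref{eq:ordern} forward in time, with the Cauchy data of $(1-\beta)H_++\beta H_-$ at $t_0$. This amounts to two transport equations, so the gradient of $H_n$ lies in $\cB$ by (F1). By uniqueness the averages of $H_n$ are $H_\pm$, and hence the second equation in \eqref{eq:ordern} holds. Since $f_1=0$, the function $H_1$ depends on $\alpha$ only through $\beta$.

Truncate the series after the order $K$. Subtracting from $H$ a term of order $\eps^{K+1}$ that is independent of $\alpha$ makes \eqref{eq:constraint} exact. Then $R=O(\eps^{K+1})$ in $\cB$, and it remains to remove the ends of $R$. The end $J^\uparrow$ is independent of $t$, and $R^\uparrow=\rho(\partial_tW^\uparrow+g)+(\partial_zP)^\uparrow$. Define $\varpi(t)$ and $\omega(\alpha,t)$, both of order $\eps^{K+1}$, by
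\[
\rho\,\partial_t\omega=\varpi-R^\uparrow,\qquad\omega(\cdot,t_0)=0,\qquad\int_0^1\kappa J^\uparrow\omega\,d\alpha=0.
\]
Subtract $\chi^\uparrow J^\uparrow\int_{t_0}^t\omega\,dt'$ from $H$, and $\chi^\uparrow\varpi$ from $\partial_zP$. This preserves \eqref{eq:constraint} and makes $R^\uparrow$ vanish. The lower end is treated in the same way.
\end{proof}

\subsection{The second variation}\label{sec:variation}

The shear in the approximate solution is very large, and so is the growth rate of its Kelvin-Helmholtz modes. The second variation of the action is nevertheless positive, uniformly in $\eps$.

\begin{lemma}\label{lem:coercive}
Let $\eps$ be small. Let $\eta=\nabla^\perp\psi$, where $\psi$ is smooth, compactly supported, odd and $2\eps$-periodic in $x$, and vanishes at $t_0$ and $t_1$. Then
\[
Q(\eta):=\iint\rho\abs{D\eta}^2-\nabla^2p(\eta,\eta)\geq\frac1C\iint\abs{D\eta}^2.
\]
\end{lemma}

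\begin{proof}
By symmetry it suffices to integrate over $0<x<\eps$, where $\beta'\geq0$. Norms are $L^2$ norms in space-time. The Poincar\'e inequality along trajectories gives $\norm\eta\leq C\norm{D\eta}$.

Let $\tau=(\eps\partial_zX,1)$. Then $\tau\cdot\nabla$ is the derivative $\partial_z$ at fixed $\alpha$, and $\partial_x=(\eps\kappa J)^{-1}\partial_\alpha$. We write $\eta=\eta_1e_1+\eta_2\tau$.

\textbf{Step 1. The pressure Hessian.} Since $\nabla p=(-\eps\rho D^2X,\partial_zP+\eps^2\cN)$, we have
\[
\nabla^2p(\tau,\tau)=\partial_z^2P+O(\eps^2),\quad\nabla^2p(\tau,e_1)=O(\eps),\quad\partial_x^2p=-\frac{\partial_\alpha(\rho D^2X)}{\kappa J}.
\]
Differentiating \eqref{eq:residual} in $z$ and using $DJ=-J\partial_zW$, we find
\[
-\partial_z^2P=\rho JD^2(1/J)+O(\eps^2).
\]
By \eqref{eq:firstorder}, also after differentiation in $t$ and $z$,
\begin{align}\label{eq:Walpha}
\partial_\alpha W=\beta'\big(\partial_\beta W^\beta+O(\eps)\big)+O(\eps^2).
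\end{align}
Moreover $\partial_\alpha\rho=O(\beta')$, $\partial_\alpha X=\kappa J$ and $[\partial_\alpha,D]=(\partial_\alpha W)\partial_z$. Since $\kappa\geq\eps$, it follows that
\[
-\partial_x^2p=\rho\frac{D^2J}J+O\Big(\frac{\beta'}\kappa+\eps\Big).
\]

\textbf{Step 2. Completing squares.} If $\varphi>0$ and if $\phi$ vanishes at $t_0$ and $t_1$, integration by parts along trajectories gives
\[
\iint\rho(D\phi)^2+\rho\frac{D^2\varphi}\varphi\phi^2=\iint\rho\varphi^2\big(D(\phi/\varphi)\big)^2.
\]
We use this with $(\phi,\varphi)=(\eta_1,J)$ and with $(\phi,\varphi)=(\eta_2,1/J)$. Note that $D\eta=(D\eta_1+\eps D(\eta_2\partial_zX),D\eta_2)$, and that $J$, $1/J$ and $DJ$ are bounded. Using the Poincar\'e inequality once more, we obtain for small $\eps$
\begin{align}\label{eq:almost}
Q(\eta)\geq\frac1C\norm{D\eta}^2-C\iint\frac{\beta'}\kappa\eta_1^2.
\end{align}

\textbf{Step 3. The shear controls the last term.} The field $D\eta-\eta\cdot\nabla v$ is divergence-free, and $\psi$ vanishes at $x=0$ and $x=\eps$. Testing this field with $\nabla\psi$ gives
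\[
\iint\eta\wedge(\eta\cdot\nabla v)=\iint\eta\wedge D\eta\leq C\norm{D\eta}^2.
\]
We have $\eta\cdot\nabla v=\eta_1\partial_xv+\eta_2\partial_zv$. Since $e_1\wedge\tau=1$, the condition $\divv v=0$ reads $\tau\wedge\partial_xv=e_1\wedge\partial_zv=\partial_zW$. Also $\tau\wedge\partial_zv=O(\eps)$. Hence
\[
\eta\wedge(\eta\cdot\nabla v)=\eta_1^2\,\partial_xW+O(\abs\eta^2).
\]
By \eqref{eq:streams} and \eqref{eq:Walpha}, $\partial_xW\geq\beta'/(C\eps\kappa)-C$. Therefore
\[
\iint\frac{\beta'}\kappa\eta_1^2\leq C\eps\norm{D\eta}^2.
\]
Together with \eqref{eq:almost} this proves the lemma.
\end{proof}

\subsection{Correcting the flow map}\label{sec:correct}

Fix a large even integer $k$. We write $a\preceq b$ if $a\leq C\eps^{-\gamma}b$ with an exponent $\gamma$ that depends only on $k$. In particular $\gamma$ does not depend on $K$.

Let $\Psi(y,t)$ be the flow map of $v$ with $\Psi(y,t_0)=y$, and set
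\[
M=\nabla_y\Psi,\quad\varrho=\rho(\cdot,t_0),\quad\mathsf f=f\circ\Psi,\quad\mathsf H=(\nabla^2p)\circ\Psi.
\]
In the coordinates $(\alpha,z)$ the flow is that of the equation $\dot z=W(\alpha,z,t)$, so it is smooth uniformly in $\eps$. In the change of coordinates each derivative costs a fixed power of $\eps$, because $\kappa\geq\eps$. Hence $M$, $M^{-1}$, $\varrho$, $\mathsf H$ and their derivatives up to order $3k$ are $\preceq1$.

Let $\cX$ be the space of symmetric, $2\eps$-periodic fields in $H^k(I;H^k(\Omega))$. Then $\norm{\mathsf f}_\cX\preceq\eps^K$. Let $\cH^l$ be the space of symmetric, $2\eps$-periodic, divergence-free fields in $H^l(\Omega)$, and let $\PP$ be the Leray projector. The elements of $\cH^0$ have zero horizontal mean, and they are the fields $\nabla^\perp\psi$ with $\psi\in H^1$ odd and $2\eps$-periodic. Define
\[
\cL\zeta=\PP M^T\big(\varrho\,\partial_t^2(M\zeta)+\mathsf HM\zeta\big).
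\]

\begin{lemma}\label{lem:linear}
For every $F\in H^{k-2}(I;\cH^k)$ there is a unique divergence-free $\zeta\in\cX$ that vanishes at $t_0$ and $t_1$ and solves $\cL\zeta=F$. It satisfies $\norm\zeta_\cX\preceq\norm F_{H^{k-2}(I;H^k)}$.
\end{lemma}

\begin{proof}
The weak form of $-\cL$ on $H^1_0(I;\cH^0)$ is
\[
\mathcal Q(\zeta,\zeta')=\iint\varrho\,\partial_t(M\zeta)\cdot\partial_t(M\zeta')-\mathsf HM\zeta\cdot M\zeta'.
\]
If $\zeta=\nabla^\perp\psi$, then $(M\zeta)\circ\Psi^{-1}=\nabla^\perp(\psi\circ\Psi^{-1})$, because $\det M=1$. Lemma \ref{lem:coercive} and density therefore give
\begin{align}\label{eq:coercive}
\norm\zeta^2_{H^1L^2}\preceq\mathcal Q(\zeta,\zeta).
\end{align}
This implies uniqueness.

For existence, apply the Lax-Milgram lemma in the subspace of fields whose spatial Fourier transform is supported in a fixed ball. This subspace is invariant under $\Delta$. The form $\mathcal Q$ contains no spatial derivatives of its arguments, so
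\[
\abs{\mathcal Q(\zeta,\Delta^k\zeta)-\mathcal Q(\Delta^{k/2}\zeta,\Delta^{k/2}\zeta)}\preceq\norm\zeta_{H^1H^{k-1}}\norm\zeta_{H^1H^k}.
\]
Testing with $\zeta$ and with $\Delta^k\zeta$ and using \eqref{eq:coercive}, we obtain
\[
\norm\zeta_{H^1L^2}\preceq\norm F_{L^2L^2},\qquad\norm\zeta_{H^1H^k}\preceq\norm F_{L^2H^k}+\norm\zeta_{H^1H^{k-1}}.
\]
Interpolation gives $\norm\zeta_{H^1H^k}\preceq\norm F_{L^2H^k}$, uniformly in the radius of the ball. We let this radius tend to infinity.

The same argument at a fixed time shows that $\PP\varrho M^TM$ is invertible on $\cH^k$, with an inverse of norm $\preceq1$. We can therefore solve the equation for $\partial_t^2\zeta$, and differentiate it $k-2$ times in $t$.
\end{proof}

We look for an exact flow map $\tilde\Psi=\Psi+\eta$ with $\eta\in\cX$. It describes a solution of the Euler equations with initial density $\varrho\circ\tilde\Psi(\cdot,t_0)^{-1}$ if
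\begin{align}\label{eq:lagrange}
\det\nabla\tilde\Psi=1\quad\text{and}\quad\nabla\tilde\Psi^T\varrho(\partial_t^2\tilde\Psi+ge_2)\text{ is curl-free}.
\end{align}
Indeed, a symmetric curl-free field on $\Omega$ is a gradient, and this defines the pressure.

By the Piola identity, the first condition in \eqref{eq:lagrange} reads
\[
\divv(M^{-1}\eta)+\det\nabla\eta=0.
\]
Let $B(\eta)=(1-\PP)(\eta_1\partial_2\eta_2,-\eta_1\partial_1\eta_2)$, where $\eta_1$ and $\eta_2$ now denote the Cartesian components. Then $\divv B(\eta)=\det\nabla\eta$. So the first condition holds if $\eta=M(\zeta-B(\eta))$ with $\divv\zeta=0$.

For the second condition we use $\varrho(\partial_t^2\Psi+ge_2)=\mathsf f-(\nabla p)\circ\Psi$. Up to the gradient of $p\circ\Psi+\eta\cdot(\nabla p)\circ\Psi$, the field in \eqref{eq:lagrange} equals
\[
M^T(\varrho\,\partial_t^2\eta+\mathsf H\eta)+M^T\mathsf f+\nabla\eta^T(\mathsf f+\varrho\,\partial_t^2\eta).
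\]
It therefore suffices to find a fixed point of the map
\begin{align}\label{eq:fixed}
\eta\mapsto M\cL^{-1}\Big[\cL B(\eta)-\PP M^T\mathsf f-\PP\nabla\eta^T(\mathsf f+\varrho\,\partial_t^2\eta)\Big]-MB(\eta).
\end{align}

The quadratic terms lose no derivative. The field $B(\eta)$ is curl-free, and its divergence is a product of first derivatives. The field $\PP(\nabla\eta^T\phi)$ is divergence-free, and its curl is $\sum_i\nabla\phi_i\wedge\nabla\eta_i$. Hence the two bilinear maps are bounded from $H^k(\Omega)\times H^k(\Omega)$ to $H^k(\Omega)$. They also preserve the symmetry.

By Lemma \ref{lem:linear}, on a ball of radius $r\leq1$ in $\cX$ the map \eqref{eq:fixed} has norm $\preceq\eps^K+r^2$ and Lipschitz constant $\preceq\eps^K+r$. Choose $K$ large in terms of $k$, and $r=\eps^{K/2}$. If the exponent in these bounds is $\gamma$, we may instead take $r=\eps^{K-\gamma-1}$ with $K>2\gamma+2$. For small $\eps$ the map is then a contraction of this ball into itself, and we obtain a fixed point with
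\begin{align}\label{eq:small}
\norm\eta_\cX\preceq\eps^K.
\end{align}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:realize} for $\mu=0$]
Let $K$ be large. By \eqref{eq:small}, the map $\Psi^{-1}\circ\tilde\Psi$ is $\cC^1$-close to the identity, so $\tilde\Psi(\cdot,t)$ is a diffeomorphism. Define
\[
\rho_N\circ\tilde\Psi=\varrho,\qquad v_N\circ\tilde\Psi=\partial_t\tilde\Psi.
\]
By \eqref{eq:lagrange} this is a solution of the Euler equations, and it is of class $\cC^m$ if $k$ is large. It differs from $(\rho,v)$ by functions in a Sobolev space of high order, and in particular it has no net flux. Again by \eqref{eq:small},
\[
\norm{\rho_N-\rho}_{L^\infty}+\norm{v_N-v}_{L^\infty}\preceq\eps^K,
\]
which tends to zero.

It remains to examine the approximate solution. By \eqref{eq:firstorder} we have $v=W^{\beta(\alpha)}e_2+O(\eps)$ and $J=J^{\beta(\alpha)}+O(\eps)$. The bound for $\abs{v_N}$ thus follows from Lemma \ref{lem:streams}. Finally,
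\[
\int_\T G(\rho,v)\,dx=\int_0^1G(\rho,v)\,\kappa J\,d\alpha\to\sum_\pm c_\pm G(\rho_\pm,w_\pm e_2)
\]
uniformly on $S$, because $J^0=c_+$ and $J^1=c_-$.
\end{proof}

\section{Application to Rayleigh-Taylor}

We now prove Proposition \ref{prop:streams}. We perturb \eqref{eq:target} among the self-similar solutions, in such a way that each front emits a thin filament, and we check that the pressure stays almost concave. We then continue the filaments to infinity. Constants may depend on $t_0$ and $t_1$, but not on $\delta$.

\subsection{Self-similar solutions}

Let $b=gt^2/4$ and $\xi=z/b$. We look for solutions of \eqref{eq:cV} of the form $c=c(\xi)$, $V=\dot b\,s(\xi)$. The layer \eqref{eq:target} corresponds to $s=1$. With $Y=\xi+s\Phi'(c)$, the equations become
\begin{align}\label{eq:ode}
\frac{dc}{d\xi}=\frac{(2-s)\Phi}{2Y^2+s^2\Phi\abs{\Phi''}},\qquad\frac{ds}{d\xi}=-\frac{(2-s)Y}{2Y^2+s^2\Phi\abs{\Phi''}}.
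\end{align}
For $0<s<2$ we can use $c$ as the independent variable. Then \eqref{eq:ode} is equivalent to
\begin{align}\label{eq:odec}
\xi=-(s\Phi)_c,\qquad\xi_c=\frac{2\Phi s_c^2+s^2\abs{\Phi''}}{2-s},
\end{align}
and we have $Y=-\Phi s_c$. Eliminating $\xi$ and setting $u=1/(2-s)$, we get
\[
(\Phi^2u_c)_c=-2\Phi\abs{\Phi''}\,u(2u-1)(u-1).
\]
Finally, let $\theta=(\rho_-c-\rho_+(1-c))/d(c)\in(-1,1)$. Then $\theta_c=2\rho_+\rho_-d^{-2}$ and
\[
\Phi^2\theta_c=\frac{(\rho_+-\rho_-)^2}{8\rho_+\rho_-}(1-\theta^2)^2,\qquad\frac{\Phi\abs{\Phi''}}{\theta_c}=\frac{(\rho_+-\rho_-)^2}{4\rho_+\rho_-}(1-\theta^2).
\]
The densities drop out, and we arrive at
\begin{align}\label{eq:u}
\big((1-\theta^2)^2u_\theta\big)_\theta=-4(1-\theta^2)\,u(2u-1)(u-1).
\end{align}
Fix $u_*=5t_1/t_0$.

\begin{lemma}\label{lem:ode}
For small $\delta>0$, the even solution of \eqref{eq:u} with $u(0)=1-\delta$ reaches the value $u_*$ for the first time at points $\pm\theta_\delta$ with $1-\theta_\delta\geq\delta/C$. It satisfies $u\geq1-C\delta$ on $[-\theta_\delta,\theta_\delta]$, and $u\to1$ in $\cC^\infty_{loc}(-1,1)$ as $\delta\to0$. Moreover, for $\theta\leq\theta_\delta$,
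\begin{align}\label{eq:asymptotics}
u-1=\frac{\delta(1+o(1))}{4(1-\theta)},\qquad u_\theta=\frac{\delta(1+o(1))}{4(1-\theta)^2}\qquad\text{as }(\delta,1-\theta)\to0.
\end{align}
\end{lemma}

\begin{proof}
Write $u=1+\delta\phi$. The linearization of \eqref{eq:u} at $u=1$ has the solution $\theta$. We therefore consider the Wronskian $\mathcal W=(1-\theta^2)^2(\theta\phi_\theta-\phi)$, which satisfies
\[
\mathcal W(0)=1,\qquad\mathcal W_\theta=-4\delta\,\theta(1-\theta^2)\phi^2(2u+1),\qquad\Big(\frac\phi\theta\Big)_\theta=\frac{\mathcal W}{\theta^2(1-\theta^2)^2}.
\]
On compact subintervals of $(-1,1)$, the function $\phi$ and its derivatives stay bounded as $\delta\to0$, by smooth dependence on the data. For $\theta\geq1/2$, and as long as $u\leq u_*$ and $1/2\leq\mathcal W\leq2$, the last identity gives
\[
\frac1{C(1-\theta)}-C\leq\phi\leq\frac C{1-\theta}.
\]
The lower bound implies $u\geq1-C\delta$ and $1-\theta\geq\delta/C$. The upper bound then implies $\abs{\mathcal W-1}\leq C\delta\log(1/\delta)$. So the bounds on $\mathcal W$ persist until $u$ reaches $u_*$. Integrating the last identity with $\mathcal W=1+o(1)$ gives \eqref{eq:asymptotics}.
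\end{proof}

By \eqref{eq:odec}, this defines a self-similar solution on a bounded interval of $\xi$, on which $c$ is increasing. Its potential is $h^{ss}=b\,(s\Phi+\xi c)$. It converges smoothly to \eqref{eq:target} on compact subsets of $\mathscr U$. Since $c_\pm\geq\delta/C$, equation \eqref{eq:ode} shows that every derivative of $c$ and $s$ is bounded by a power of $1/\delta$.

From now on we discuss the upper end, where $c_-$ is small. The lower end is handled by the same arguments, with the indices $\pm$ exchanged and $z$ replaced by $-z$. Let $\ell_0=\abs{\Phi'(1)}$ and $\ell_1=\abs{\Phi''(1)}$. In terms of $c$, the asymptotics \eqref{eq:asymptotics} say that, as $(\delta,c_-)\to0$,
\begin{align}\label{eq:front}
u-1=\frac{\rho_-\delta}{8\rho_+c_-}(1+o(1)),\qquad c_-s_c=(s-1)(2-s)(1+o(1)).
\end{align}
Consequently $1<s\leq2-1/u_*$ near the upper end, and
\begin{align}\label{eq:front2}
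Y=-\ell_0(s-1)(2-s)+o(1),\qquad\xi=\ell_0\big(1+(s-1)^2\big)+o(1).
\end{align}

\subsection{The pressure is almost concave}

\begin{lemma}\label{lem:concave}
For small $\delta$ the self-similar solution satisfies $\partial_zw_\pm>0$. Moreover, $t^2\partial_z\Pi\geq-o(1)$ uniformly as $\delta\to0$.
\end{lemma}

\begin{proof}
On compact subsets of $\mathscr U$ this follows from the convergence to \eqref{eq:target}, where $\Pi$ is constant and $\partial_z\bar w_\pm>0$. It thus suffices to prove both claims near the upper end, with an error that tends to zero as $(\delta,c_-)\to0$.

Write $w_\pm=\dot b\,\omega_\pm(\xi)$, and let a prime denote $d/d\xi$. Put $\sigma_\pm=t\partial_zw_\pm=2\omega_\pm'$ and $y_\pm=2(\omega_\pm-\xi)$. The continuity equations and the $z$-derivatives of the momentum equations read
\begin{align}\label{eq:sigma}
y_\pm c_\pm'=-\sigma_\pm c_\pm,\qquad y_\pm\sigma_\pm'+\sigma_\pm(\sigma_\pm-1)=\frac{t^2\partial_z\Pi}{\rho_\pm}.
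\end{align}

We first claim that $\sigma_-\geq1-o(1)$. We have $\omega_-=s\ell$ with $\ell=\Phi/c_-$, and $\ell\to\ell_0$, $2\ell_c\to\ell_1$ as $c\to1$. By \eqref{eq:odec} and \eqref{eq:front},
\[
\sigma_-=\frac{2(s\ell)_c}{\xi_c}=(1+o(1))\,\frac{2\ell_0(s-1)(2-s)^2+c_-\ell_1s(2-s)}{2\ell_0(s-1)^2(2-s)^2+c_-\ell_1s^2}.
\]
The numerator exceeds the denominator by $2(s-1)\big(\ell_0(2-s)^3-c_-\ell_1s\big)$. This is nonnegative for small $c_-$, because $2-s\geq1/u_*$. The claim follows.

Since $c'>0$, the first equation in \eqref{eq:sigma} gives $0<y_-\leq C$. Also $-C\leq y_+\leq-\ell_0$, by \eqref{eq:front2} and because $\omega_+<0$. Hence $\sigma_+>0$, and
\[
\frac{c_+\sigma_+}{\abs{y_+}}=c'=\frac{c_-\sigma_-}{y_-}.
\]
Now differentiate $c_\pm'=-c_\pm\sigma_\pm/y_\pm$, using $y_\pm'=\sigma_\pm-2$ and \eqref{eq:sigma}. Since $c_+''+c_-''=0$, we obtain
\[
t^2\partial_z\Pi\sum_\pm\frac{c_\pm}{\rho_\pm y_\pm^2}=3\sum_\pm\frac{c_\pm}{y_\pm^2}\sigma_\pm(\sigma_\pm-1)\geq\frac{3c_-\sigma_-}{y_-^2}\Big(\sigma_--1-\frac{y_-}{\abs{y_+}}\Big).
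\]
The sum on the left is at least $\max\{1,c_-/y_-^2\}/C$. Where the last bracket is negative we have $\sigma_-\leq C$. Therefore
\[
t^2\partial_z\Pi\geq-C\min\Big\{1,\frac{c_-}{y_-^2}\Big\}\big(o(1)+y_-\big)\geq-o(1)-C\sqrt{c_-}.\qedhere
\]
\end{proof}

\subsection{Continuing the filaments}

Set $n=c_-/\delta$ and $U=(n,V)$. In these variables \eqref{eq:cV} takes the form
\begin{align}\label{eq:filament}
\begin{split}
\partial_tn+\ell_0\partial_z(nV)&=\delta\,\partial_z\Gamma_1(U,\delta),\\
\partial_tV+\ell_0V\partial_zV&=g+\delta\,\partial_z\Gamma_2(U,\delta),
\end{split}
\end{align}
with smooth functions $\Gamma_1$ and $\Gamma_2$.

Let $U^{ss}$ be the self-similar solution in the region $3/2\leq u\leq u_*$. By \eqref{eq:front} and \eqref{eq:front2}, the quantities $n$, $1/n$ and $1/\abs Y$ are bounded there. Hence \eqref{eq:ode} shows that all derivatives of $U^{ss}$ are bounded uniformly in $\delta$. Moreover, $s$ converges to $1+\sqrt{\xi/\ell_0-1}$. The characteristics $\dot z=\ell_0V$ of this limit are the curves
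\[
\gamma_a(t)=\frac{\ell_0g}4\big(t^2+(t-t_0/a)^2\big),
\]
along which $u=at/t_0$. By the choice of $u_*$, the region between $\gamma_2$ and $\gamma_4$ lies in $\{3/2<u<u_*\}$ for $t\in I$ and small $\delta$.

Extend $U^{ss}(\cdot,t_0)$ from $[\gamma_2(t_0),\gamma_4(t_0)]$ to a function $U_0$ on $\R$ that is constant for large $\abs z$. We choose it with all derivatives bounded uniformly in $\delta$, and with
\[
n_0\geq1/C,\qquad\partial_zV_0\geq0,\qquad gt_0/2\leq V_0\leq gt_0.
\]
Let $U^0$ solve \eqref{eq:filament} with data $U_0$ and without the terms of order $\delta$. Since $\partial_zV_0\geq0$, its characteristics do not cross. Let $U^{i+1}$ solve \eqref{eq:filament} with data $U_0$ and with $\Gamma_1$ and $\Gamma_2$ evaluated at $U^i$. Each step consists of a Burgers equation with a given small source, followed by a linear transport equation. Induction along characteristics shows the following for each $i$ and small $\delta$, with all estimates in every $\cC^l$.
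\begin{itemize}
\item The function $U^i$ is smooth on $S$ and bounded uniformly in $\delta$. We have $n^i\geq1/C$ and $U^{i+1}-U^i=O(\delta^{i+1})$.
\item Outside a fixed bounded set, $U^i$ is locally independent of $z$ and solves \eqref{eq:filament} exactly.
\item We have $U^i-U^{ss}=O(\delta^{i+1})$ between $\gamma_{2+a}$ and $\gamma_{4-a}$, for every $a\in(0,1)$.
\end{itemize}
For the last point, note that $U^{ss}$ solves \eqref{eq:filament} with the same data between $\gamma_2$ and $\gamma_4$. For small $\delta$, backward characteristics from the region with parameter $a$ stay in the region with parameter $a/2$.

Fix a large integer $K$. Define $h^{out}$ by
\[
\partial_th^{out}=V^K\Phi(1-\delta n^K),\qquad\partial_zh^{out}(\cdot,t_0)=1-\delta n_0,
\]
with the additive constant chosen such that $h^{out}=h^{ss}$ at time $t_0$ between $\gamma_2$ and $\gamma_4$. Then $\partial_zh^{out}=1-\delta n^K+O(\delta^{K+2})$. It follows that $h^{out}$ solves \eqref{eq:h} up to an error $O(\delta^K)$, and exactly for large $z$. Between $\gamma_{5/2}$ and $\gamma_{7/2}$ the gradients of $h^{out}$ and $h^{ss}$ differ by $O(\delta^{K+1})$, and hence so do the functions themselves. We glue them with a cutoff in this region, and we do the same at the lower end.

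The result is a function $h^{app}$ on $S$ that solves \eqref{eq:h} up to an error $O(\delta^K)$ in every $\cC^l$, supported in a fixed bounded set. The associated quantities satisfy
\begin{align}\label{eq:bounds}
c_\pm\geq\delta/C,\qquad gt_0/3\leq V\leq2gt.
\end{align}
Every derivative of $\nabla h^{app}$ is bounded by a power of $1/\delta$ whose exponent does not depend on $K$.

Let $\Pi$ be defined by the momentum equation of the heavy fluid. The equation of the light fluid gives the same value up to $O(\delta^K)$. Above $\gamma_{5/2}$ we have $w_+=O(\delta)$ and $w_-=\ell_0V^0+O(\delta)$ in every $\cC^l$. Therefore $\Pi=\rho_+g+O(\delta)$ there, also in every $\cC^l$, and $\partial_zw_\pm(\cdot,t_0)\geq-C\delta$. In the corresponding lower region $\Pi=\rho_-g+O(\delta)$.

Together with Lemma \ref{lem:concave}, this shows that $h^{app}$ has property (a) of Proposition \ref{prop:streams}. Integrating $\partial_z\Pi\geq-o(1)$ over the bounded self-similar region gives $\Pi\geq\rho_-g-o(1)$. Property (b) follows from \eqref{eq:bounds}, since $\Phi/c_\pm$ is bounded. On compact subsets of $\mathscr U$, property (c) follows from Lemma \ref{lem:ode}. Near and beyond the upper front, $c_-$ is small by monotonicity and by the bound $c_-\leq C\delta$ in the outer region, while $\abs{w_+}\leq Cc_-$. The lower front is analogous. So (c) holds uniformly on $S$.

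\subsection{Passing to an exact solution}

\begin{proof}[Proof of Proposition \ref{prop:streams}]
We solve \eqref{eq:h} for $h=h^{app}+\phi$ with $\phi\in H^6(S)\cap H^1_0(S)$. The linearization at $h^{app}$ is an operator in divergence form with the coefficient matrix $\nabla^2\Lambda(\nabla h^{app})$. By \eqref{eq:bounds}, the inverse of its ellipticity constant and the derivatives of its coefficients are bounded by powers of $1/\delta$. The Lax-Milgram lemma gives the $H^1$ estimate. Differentiating in $z$ and recovering the time derivatives from the equation, we see that the inverse operator maps $H^4$ to $H^6\cap H^1_0$ with norm at most $C\delta^{-\gamma}$. Here $\gamma$ does not depend on $K$. After increasing $\gamma$, the same bound holds for the second derivative of the nonlinear operator on the ball of radius $\delta^2$ in $H^6$.

For large $K$ and small $\delta$, the contraction principle now gives a solution with $\norm\phi_{H^6}\leq C\delta^{K-\gamma}$. By elliptic regularity $\phi\in H^\infty(S)$, so that $c,V\in\cB$. The quantities $c$, $V$, $w_\pm$, $\Pi$ and their first derivatives are rational functions of the derivatives of $h$ up to third order, with denominators bounded below by powers of $\delta$. For large $K$ they therefore change by $O(\delta^2)$ when $\phi$ is added. Hence the solution is regular and inherits (a)--(c) from $h^{app}$.
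\end{proof}

\appendix
\section{Small viscosity}\label{app}

We prove the last part of Theorem \ref{thm:realize}. Since $N$ is fixed, this is the inviscid limit toward a classical solution, for which we refer also to \cite{Da}. We give the argument because our flows do not decay at infinity.

Fix a large integer $l$, and take $k$ in Section \ref{sec:correct} much larger than $l$. Denote the Euler solution by $(\rho^E,v^E,p^E)$. On $\{z>0\}$ it differs by functions of high Sobolev regularity from a smooth shear flow with density $\rho^\uparrow(x)$, velocity $w^\uparrow(x,t)e_2$ and pressure gradient $-\Pi^\uparrow(t)e_2$. This shear flow satisfies $\rho^\uparrow(\partial_tw^\uparrow+g)=\Pi^\uparrow$ and $\int_\T w^\uparrow dx=0$. Let $\omega^\uparrow(x,t)$ and $\varpi^\uparrow(t)$ solve the linear problem
\[
\rho^\uparrow\partial_t\omega^\uparrow=\mu\,\partial_x^2(w^\uparrow+\omega^\uparrow)+\varpi^\uparrow,\qquad\int_\T\omega^\uparrow dx=0,\qquad\omega^\uparrow(\cdot,t_0)=0.
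\]
By energy estimates, both functions are $O(\mu)$ in every $\cC^i$. Define $\omega^\downarrow$ and $\varpi^\downarrow$ in the same way, and set
\[
v^b=v^E+\sum_{\uparrow,\downarrow}\nabla^\perp\Big(\chi\int_0^x\omega\,dx'\Big),\qquad p^b=p^E-\sum_{\uparrow,\downarrow}\varpi\int_0^z\chi\,dz',
\]
where $\nabla^\perp=(-\partial_z,\partial_x)$. Then $(\rho^E,v^b,p^b)$ solves \eqref{eq:NS} up to errors $R_1$ and $R_2$ that are $O(\mu)$ in $\cC(I;H^l)$.

We look for a solution $\rho=\rho^E+r$, $v=v^b+u$, $p=p^b+q$, where $u$ is symmetric, $1/N$-periodic and divergence-free, and where $r$ and $u$ vanish at $t_0$. The equations are
\begin{align*}
\partial_tr+v\cdot\nabla r&=-u\cdot\nabla\rho^E-R_1,\\
\rho(\partial_tu+v\cdot\nabla u)+\nabla q-\mu\Delta u&=-\rho\,u\cdot\nabla v^b-r(\partial_tv^b+v^b\cdot\nabla v^b+ge_2)-R_2.
\end{align*}
The density remains in $[\rho_-,\rho_+]$. Let
\[
\mathcal E=\sum_{\abs\nu\leq l}\int_\Omega\abs{\partial^\nu r}^2+\rho\abs{\partial^\nu u}^2.
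\]
As long as $\mathcal E\leq1$, the operator $\PP\rho$ has a bounded inverse on divergence-free fields in $H^{l-1}$, by the argument of Lemma \ref{lem:linear}. Hence
\[
\norm{\partial_tu}_{H^{l-1}}\leq C\big(\mathcal E^{1/2}+\mu\norm{\nabla u}_{H^l}+\mu\big).
\]
Apply $\partial^\nu$ to the two equations and test with $\partial^\nu r$ and $\partial^\nu u$. The last estimate controls the commutator $[\partial^\nu,\rho]\partial_tu$, and we obtain
\[
\frac{d\mathcal E}{dt}+2\mu\norm{\nabla u}_{H^l}^2\leq C\big(\mathcal E+\mu^2+\mu\norm{\nabla u}_{H^l}\mathcal E^{1/2}\big),
\]
with $C$ independent of $\mu\leq1$. By Young's and Gr\"onwall's inequalities, $\mathcal E\leq C\mu^2$ on all of $I$ if $\mu$ is small.

These estimates hold uniformly for the usual approximation in which the transport equation is solved exactly and the momentum equation is projected onto bounded frequencies. This gives a solution on $I$. For large $l$ it is of class $\cC^m$, the time derivatives being obtained from the equations. It converges uniformly to $(\rho^E,v^E)$ as $\mu\to0$. This completes the proof of Theorem \ref{thm:realize}. \qed

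\end{document}
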